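\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\kb}{\bar{k}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\adj}{adj}
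\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Plane curves and the distribution of $a$-numbers]{Plane curves in characteristic two and the distribution of $a$-numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting distribution of the $a$-number of a smooth plane curve of large degree over a fixed finite field $\F_q$ of characteristic two. It is the distribution predicted by the random Dieudonn\'e module model of Cais, Ellenberg and Zureick-Brown. In particular, the proportion of ordinary curves tends to $\prod_{i\geq 1}(1+q^{-i})^{-1}$. As an application, we compute the probability that a large symmetric matrix of ternary linear forms over $\F_q$ has a smooth determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
This paper has two aims. One is to find how often a smooth plane curve over a fixed finite field of characteristic two is ordinary, and more generally how often it has a given $a$-number. The other is to deduce a Bertini theorem for symmetric determinants.

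The motivation comes from the analogue of the Cohen--Lenstra heuristics at the characteristic of the ground field. Let $C$ be a smooth projective geometrically connected curve over $k=\F_q$. Its \emph{$a$-number} $a(C)$ is the dimension of the kernel of the Cartier operator on $H^0(C,\Omega_C)$, and $C$ is ordinary if and only if $a(C)=0$. Cais, Ellenberg and Zureick-Brown \cite{cezb} defined a random principally quasi-polarized Dieudonn\'e module over $k$. They showed that, as its rank grows, the probability that it has $a$-number $r$ tends to
\begin{equation}\label{pi}
\pi_r:=q^{-\binom{r+1}{2}}\prod_{i=1}^{r}(1-q^{-i})^{-1}\prod_{i\geq 1}(1+q^{-i})^{-1}.
\end{equation}
They asked whether families of curves over $k$ follow their model as the genus grows, and they tested this numerically for hyperelliptic curves and for plane curves.

Let $\cS_d$ be the set of smooth curves of degree $d$ in $\PP^2_k$, with the uniform probability measure. For a closed point $x\in\PP^2_k$, let $q_x$ be the cardinality of the residue field $k(x)$. We write
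\[
\zeta(s)=\prod_x(1-q_x^{-s})^{-1}=\frac{1}{(1-q^{-s})(1-q^{1-s})(1-q^{2-s})}.
\]
The size of $\cS_d$ is known by work of Poonen.

\begin{thm}[Theorem 1.1 of \cite{poonen}, for $\PP^2$]\label{poonen}
As $d\to\infty$, the proportion of ternary forms of degree $d$ over $k$ which define a smooth curve tends to $\zeta(3)^{-1}$.
\end{thm}

Poonen's sieve also shows that the events $x\in C$ are asymptotically independent, with probabilities $\sigma_x:=(q_x+1)/(q_x^2+q_x+1)$; see also \cite{bdfl}. For finite sets $T_1\subseteq T$ of closed points, put
\[
\sigma(T,T_1):=\prod_{x\in T_1}\sigma_x\prod_{x\in T\setminus T_1}(1-\sigma_x).
\]
The sieve does not apply to the $a$-number, which is not defined by local conditions. The following theorem answers the question of \cite{cezb} for the $a$-numbers of plane curves in characteristic two.

\begin{thm}\label{main}
Let $q$ be a power of $2$ and let $r\geq 0$. Then
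\[
\lim_{d\to\infty}\ \Prob_{C\in\cS_d}\bigl(a(C)=r\bigr)=\pi_r.
\]
More generally, for any finite sets $T_1\subseteq T$ of closed points of $\PP^2_k$,
\[
\lim_{d\to\infty}\ \Prob_{C\in\cS_d}\bigl(a(C)=r \text{ and } C\cap T=T_1\bigr)=\pi_r\,\sigma(T,T_1).
\]
\end{thm}

For example, the proportion of ordinary curves over $\F_2$ tends to $0.4194\dots$. For every $r$ and all sufficiently large $d$, there is a smooth plane curve of degree $d$ over $\F_2$ with $a$-number $r$ and with any prescribed set of rational points.

The main idea is to count curves through the symmetric resolutions of their \emph{canonical theta characteristic}. Every curve has exactly one canonical theta characteristic, so the total count is known in advance, and sharp upper bounds are enough to determine the distribution.

\begin{remark}
When $d$ is fixed and $q$ runs through large powers of a prime, almost all plane curves are ordinary, because the generic one is \cite{koblitz}. For fixed $q$, the closest results that we know of concern cyclic covers of $\PP^1$. Sankar \cite{sankar} treats Artin--Schreier curves, and superelliptic curves in characteristic two. Garton, Thunder and Weir \cite{gtw} treat hyperelliptic curves in characteristic three. To our knowledge, it was not known for any fixed $q$ that a positive proportion of smooth plane curves are ordinary.
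\end{remark}

\begin{remark}
We do not settle the question in odd characteristic (see Remark~\ref{why two}), and we prove nothing about finer invariants of the Dieudonn\'e module. Some finer predictions of the model are false in our setting: by \cite{cezb}, the Jacobian of a sufficiently general plane curve of odd degree in characteristic two has a rational point of order two. Theorem~\ref{main} shows that the parity of $d$ has no effect on the limiting distribution of the $a$-number.
\end{remark}

We now state the application. Unlike in Theorem~\ref{poonen}, the forms here have fixed degree, and it is the size of the matrix that grows.

\begin{thm}\label{determinants}
Let $q$ be a power of $2$, and let $A_0,A_1,A_2$ be independent uniformly random symmetric $d\times d$ matrices over $\F_q$. As $d\to\infty$, the probability that $\det(x_0A_0+x_1A_1+x_2A_2)$ defines a smooth curve tends to
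\[
\delta:=\zeta(3)^{-1}\prod_{i\geq 1}\zeta(2i+1)^{-1}.
\]
\end{thm}

\subsection{Strategy}
In characteristic two, the locally exact differentials on $C$ form a line bundle $\theta$ with $\theta^{\otimes 2}\cong\Omega_C$ \cite{mumford}, and $a(C)=h^0(\theta)$. A theta characteristic on a plane curve is the cokernel of a symmetric matrix of forms. This goes back to Dixon \cite{dixon} and Catanese \cite{catanese}; see \cite{beauville}. The case of matrices of linear forms in characteristic two, and its relation to ordinarity, is due to Ishitsuka and Ito \cite{ishitsuka-ito}.

We stratify $\cS_d$ by the degrees of the entries of this matrix. We then bound each stratum by dividing the number of available matrices by the number of matrices which come from one curve, as in the orbit counting method of arithmetic statistics (for example \cite{bhargava}). This shows that large $a$-numbers are rare, and that for each $r$ only one stratum matters.

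For that stratum we need the proportion of matrices whose determinant is smooth. We impose smoothness at finitely many closed points only, and obtain an upper bound by computing moments of the kernels at these points. A direct lower bound would require a sieve at points of large degree, which we avoid. The upper bound that we get for $\Prob(a(C)=r)$ is exactly $\pi_r$. Since $\sum_r\pi_r=1$, all of these bounds must be attained.

\begin{example}
An ordinary curve gives $|\GL_d(k)|$ symmetric $d\times d$ matrices of linear forms, one for each basis of $H^0(\theta(1))$. There are $q^{3d(d+1)/2}$ such matrices in all. Suppose that a proportion at most $\delta+o(1)$ of them have smooth determinant. By Theorem~\ref{poonen}, the proportion of ordinary curves is then at most
\[
\frac{(1-q^{-1})\,\zeta(3)\,\delta}{\prod_{i\geq 1}(1-q^{-i})}+o(1)=\prod_{i\geq 0}(1-q^{-2i-1})+o(1)=\pi_0+o(1).
\]
\end{example}

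\begin{remark}\label{why two}
In characteristic $p$, the locally exact differentials form a vector bundle of rank $p-1$. When $p>2$ it is not a line bundle, and we do not know how to describe its resolutions by linear conditions on a matrix. For $p=2$ such conditions are given in Definition~\ref{type}.
\end{remark}

\subsubsection{Organization of the paper}
Section~\ref{sec:theta} constructs and counts the symmetric resolutions of $\theta$. Section~\ref{sec:strata} introduces the stratification and bounds the small strata (Proposition~\ref{tight}). Section~\ref{sec:local} bounds the probability that a random symmetric matrix has smooth determinant (Proposition~\ref{smooth bound}). The two main theorems are proved in Section~\ref{sec:proof}.

\subsection{Notation}
From now on $q$ is a power of $2$ and $d\geq 3$. Let $S=k[x_0,x_1,x_2]$, with irrelevant ideal $\m$ and fraction field $K$. Put $h(n)=\dim S_n$, so that $h(n)=0$ for $n<0$, and put $D=h(d)-1=\binom d2+2d$. We write $n_+=\max(n,0)$ and
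\[
\gamma_Q(n)=\prod_{i=1}^n(1-Q^{-i})\quad(0\leq n\leq\infty),\qquad \gamma=\gamma_q.
\]
Note that $\gamma(n)>1/4$. Theorem~\ref{poonen} says that
\begin{equation}\label{total}
|\cS_d|\sim q^D(1-q^{-1})^{-1}\zeta(3)^{-1}.
\end{equation}
We will use Euler's identities, valid for $Q>1$:
\begin{gather}
\sum_{j\geq 0}\frac{Q^{-\binom{j+1}{2}}}{\gamma_Q(j)}=\prod_{i\geq 1}(1+Q^{-i}),\label{euler1}\\
\sum_{j\geq 0}\frac{(-1)^jQ^{-j}}{\gamma_Q(j)}=\prod_{i\geq 1}(1+Q^{-i})^{-1}=\prod_{i\geq 0}(1-Q^{-2i-1}).\label{euler2}
\end{gather}
The first one gives $\sum_r\pi_r=1$.

\section{The canonical theta characteristic}\label{sec:theta}

In this section we fix a curve $C\in\cS_d$ with equation $f\in S_d$, and attach a set of symmetric matrices to it. We give the construction in full, since we need it in characteristic two and must keep track of all the choices.

\subsection{Generalities}
Let $F$ be the absolute Frobenius of $C$. Let $\theta\subset F_*\Omega_C$ be the sheaf of locally exact differentials, which is also the kernel of the Cartier operator. If $dt$ is a local generator of $\Omega_C$, then $1,t$ is a local basis of $F_*\cO_C$. Hence $\theta$ is a line bundle with local generator $dt$, on which a function $g$ acts by $dt\mapsto g^2dt$. It follows that the natural map
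\[
\theta^{\otimes 2}=F^*\theta\longrightarrow\Omega_C
\]
is an isomorphism. It sends $s\otimes s$ to the exact differential $s$. Put
\[
N:=\bigoplus_{n\in\Z}H^0(C,\theta(n)),\qquad\text{so that}\qquad a(C)=\dim N_0.
\]

The residue map identifies $H^0(C,\Omega_C(n))$ with $(f^{-1}S/S)_{n-3}$. On the chart $x_0=1$, it sends $g/f$ to $g\omega$, where $\omega=dx_1/\partial_2f=dx_2/\partial_1f$. We thus obtain a symmetric $S$-bilinear pairing
\[
\lambda\colon N\times N\longrightarrow f^{-1}S/S\subset K/S
\]
which lowers degrees by $3$.

The eight squarefree monomials form a basis of $S$ over its subring of squares, and likewise for $K$. For $u\in K$, let $\kappa(u)$ be the square root of the coefficient of $x_0x_1x_2$ in $u$. The map $\kappa$ is additive and satisfies $\kappa(g^2u)=g\kappa(u)$. It maps $S_{2n+3}$ onto $S_n$ for every $n\in\Z$, and the kernel is a $k$-subspace spanned by monomials.

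\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}
\item The $S$-module $N$ is finitely generated, of projective dimension one.
\item The pairing $\lambda$ induces an isomorphism $N\to\Hom_S(N,K/S)$.
\item If $s\in N_e$ and $u\in(f^{-1}S)_{2e-3}$ lifts $\lambda(s,s)$, then $\kappa(u)\in S_{e-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The full module of sections of a line bundle on a curve is finitely generated and has depth two. So (1) follows from the Auslander--Buchsbaum formula.

Since $f$ kills $N$, we have
\[
\Hom_S(N,K/S)=\Hom_S(N,f^{-1}S/S)=\bigoplus_n\Hom_{\cO_C}(\theta,\Omega_C(n)).
\]
The isomorphism $\theta^{\otimes 2}\cong\Omega_C$ identifies the last module with $N$. This proves (2).

For (3), write $u=g/f$. On the chart $x_0=1$, the differential $g\omega$ is the image of $s\otimes s$, so it is killed by the Cartier operator. By the formula of St\"ohr and Voloch \cite{sv}, the Cartier operator sends $g\omega$ to $(\partial_1\partial_2(fg))^{1/2}\omega$. The form $fg$ has odd degree, so $(\partial_1\partial_2(fg))^{1/2}$ is the dehomogenization of $\kappa(fg)$. As $f$ is irreducible and not proportional to $x_0$, it divides $\kappa(fg)$. Hence $\kappa(u)=\kappa(fg)/f$ lies in $S$.
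\end{proof}

\subsection{Symmetric resolutions}

\begin{defn}\label{type}
The \emph{type} of $C$ is the multiset of degrees of a minimal system of homogeneous generators of $N$. For a multiset $\be=(e_1,\dots,e_m)$ of integers, let $m_e$ be the multiplicity of $e$. Let $V(\be)$ be the $k$-vector space of symmetric $m\times m$ matrices $M$ such that
\[
M_{ij}\in S_{3-e_i-e_j}\cap\m\quad\text{and}\quad\kappa(M_{ii})=0\qquad\text{for all } i,j.
\]
\end{defn}

\begin{prop}\label{resolutions}
Suppose that $C$ has type $\be$, and put
\[
E(\be):=\sum_{i,j}h(e_i-e_j)-\sum_{i<j}h(e_i+e_j-3)-\sum_ih(e_i-3).
\]
There are at least $q^{E(\be)}\prod_e\gamma(m_e)$ matrices $M\in V(\be)$ which fit into an exact sequence
\begin{equation}\label{res}
0\to\bigoplus_iS(e_i-3)\xrightarrow{\ M\ }\bigoplus_iS(-e_i)\to N\to 0.
\end{equation}
Each of them satisfies $\det M\in k^\times f$.
\end{prop}

\begin{proof}
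We consider pairs $(s,\beta)$ of the following kind. First, $s=(s_1,\dots,s_m)$ is a system of generators of $N$ with $s_i\in N_{e_i}$. Second, $\beta$ is a symmetric matrix whose entries $\beta_{ij}\in(f^{-1}S)_{e_i+e_j-3}$ lift $\lambda(s_i,s_j)$ and satisfy $\kappa(\beta_{ii})=0$. Every $s$ can be completed to such a pair. Indeed, by Lemma~\ref{basic}(3), we may correct any lift $u$ of $\lambda(s_i,s_i)$ by subtracting $x_0x_1x_2\kappa(u)^2$.

We claim that $\beta$ is invertible over $K$ and that $M:=\beta^{-1}$ has the required properties. Let $P$ be a matrix whose columns form a homogeneous basis of the relations among the $s_i$. It exists by Lemma~\ref{basic}(1). It is square and invertible over $K$ because $N$ is torsion, and its entries lie in $\m$ because $s$ is minimal. Evaluation on the $s_i$ identifies $\Hom_S(N,K/S)$ with $(P^t)^{-1}S^m/S^m$. So Lemma~\ref{basic}(2) gives $\beta S^m+S^m=(P^t)^{-1}S^m$, that is,
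\[
P^t\beta S^m+P^tS^m=S^m.
\]
By the graded Nakayama lemma, $P^t\beta\in\GL_m(S)$, and hence also $\beta P\in\GL_m(S)$. Therefore $\beta$ is invertible and $M=P(\beta P)^{-1}$. Thus $M$ is symmetric, has entries in $\m$ of the stated degrees, and gives an exact sequence \eqref{res}. The module $N$ is killed by $f$ and has length one at the prime $(f)$, so $\det M\in k^\times f$.

We next check the condition on the diagonal. We have $M=M\beta M$. The terms with $j\neq l$ in $\sum_{j,l}M_{ij}\beta_{jl}M_{li}$ cancel in pairs, so
\[
M_{ii}=\sum_jM_{ij}^2\beta_{jj},\qquad\kappa(M_{ii})=\sum_jM_{ij}\kappa(\beta_{jj})=0.
\]
Hence $M\in V(\be)$, which proves the claim.

The matrix $M$ determines the pair $(s,\beta)$. This is clear for $\beta$. If $s$ and $s'$ give the same $M$, then $s_i\mapsto s_i'$ defines a graded automorphism of $N$ which preserves $\lambda$. It comes from an automorphism of $\theta$, so it is a scalar $c\in k^\times$. Then $c^2=1$, and so $c=1$.

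It remains to count the pairs. A tuple $s$ generates $N$ if and only if it gives a basis of $N/\m N$. The number of choices of $s$ is therefore $\prod_i|N_{e_i}|\prod_e\gamma(m_e)$, and \eqref{res} gives
\[
\sum_i\dim N_{e_i}=\sum_{i,j}h(e_i-e_j)-\sum_{i,j}h(e_i+e_j-3).
\]
For a given $s$, the choices of $\beta$ form an affine space of dimension
\[
\sum_{i\leq j}h(e_i+e_j-3)-\sum_ih(e_i-3).
\]
These two quantities add up to $E(\be)$.
\end{proof}

\section{A stratification on the space of plane curves}\label{sec:strata}

Let $\cS_d(\be)\subseteq\cS_d$ be the set of curves of type $\be$. In this section we bound the size of these strata. The outcome is that we may restrict attention to the types
\[
\be_{r,d}:=(0^r,1^{d-3r})
\]
with $r$ bounded. Here and below, exponents in a multiset denote multiplicities.

\subsection{The size of a stratum}
For any finite multiset $\be$ of integers, put
\begin{align*}
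z(\be)&:=\#\{i<j\mid e_i+e_j=3\},\\
\Phi(\be)&:=\sum_{i\leq j}h(3-e_i-e_j)+\sum_{i<j}h(e_i+e_j-3)-\sum_{i,j}h(e_i-e_j)\\
&\qquad-\sum_i\bigl(h(-e_i)-h(e_i-3)\bigr).
\end{align*}

\begin{cor}[to Proposition~\ref{resolutions}]\label{stratum}
Let $\cX\subseteq\cS_d$, and let $\rho$ be the proportion of $M\in V(\be)$ whose determinant defines a curve in $\cX$. Then
\[
|\cX\cap\cS_d(\be)|\leq\rho\,q^{\Phi(\be)-z(\be)}\prod_e\gamma(m_e)^{-1}.
\]
\end{cor}

\begin{proof}
We have
\[
\dim V(\be)=\sum_{i\leq j}h(3-e_i-e_j)-z(\be)-\sum_ih(-e_i)=E(\be)+\Phi(\be)-z(\be).
\]
Distinct curves give disjoint sets of matrices in Proposition~\ref{resolutions}.
\end{proof}

\begin{lemma}\label{ghost}
The integer $\Phi(\be)$ depends only on the Laurent polynomial $\sum_i(t^{e_i}-t^{3-e_i})$.
\end{lemma}

\begin{proof}
This polynomial records the differences $m_e-m_{3-e}$. So it suffices to show that $\Phi$ does not change when we adjoin a pair $e,3-e$ to $\be$. The last sum in the definition of $\Phi$ is unchanged. An old entry $e_i$ together with the new entries contributes
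\[
h(3-e-e_i)+h(e-e_i)+h(e+e_i-3)+h(e_i-e)
\]
to the first two sums, and the same amount to the third. The new entries alone contribute $h(3-2e)+h(2e-3)+2$ to the first two sums, and again the same amount to the third.
\end{proof}

\subsection{Splitting types}
We compute $\Phi$ by projecting to a line. The corresponding splitting loci for arbitrary line bundles on plane curves are studied in \cite{larson-vemulapalli}.

Let $C\in\cS_d(\be)$. Choose linear forms $u,v$ over $\kb$ with no common zero on $C_{\kb}$. They define a map $C_{\kb}\to\PP^1_{\kb}$ of degree $d$, and we write the direct image of $\theta$ as $\bigoplus_{j=1}^d\cO(b_j-1)$. Then $N_{\kb}$ is a free $\kb[u,v]$-module with a basis in degrees $c_j:=1-b_j$. In particular,
\begin{equation}\label{a}
a(C)=\sum_j(b_j)_+.
\end{equation}
Comparing Hilbert series with \eqref{res}, we get
\begin{equation}\label{hilbert}
\sum_i(t^{e_i}-t^{3-e_i})=(1-t)\sum_jt^{c_j}.
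\end{equation}
Thus the multiset $\bc=(c_1,\dots,c_d)$ depends only on $\be$.

\begin{lemma}\label{splitting}\leavevmode
\begin{enumerate}
\item The multiset $\be$ is contained in $\bc$.
\item The multiset $(b_j)$ is stable under $b\mapsto -b$.
\item Every integer between $\min b_j$ and $\max b_j$ occurs among the $b_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $N_{\kb}/\m N_{\kb}$ is a graded quotient of $N_{\kb}/(u,v)N_{\kb}$. The left-hand side $L(t)$ of \eqref{hilbert} satisfies $t^3L(t^{-1})=-L(t)$. Hence $\sum t^{2-c_j}=\sum t^{c_j}$, which is (2).

For (3), suppose that an integer $c$ with $\min c_j<c<\max c_j$ does not occur in $\bc$. The $\kb[u,v]$-span of the basis vectors of degree less than $c$ then contains all elements of degree at most $c$. So it is stable under all linear forms, and it is a non-zero $S_{\kb}$-submodule of rank less than $d$ over $\kb[u,v]$. This is impossible, because $N_{\kb}$ is torsion-free over the domain $S_{\kb}/(f)$, which has rank $d$.
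\end{proof}

\begin{prop}\label{codim}
Let $n_1=\#\{j\mid b_j=1\}$ and $\nu=\#\{j\mid b_j\geq 2\}$. Then
\[
D-\Phi(\be)\geq\binom{n_1+1}{2}+\frac{\nu(d-2)}{4},
\]
with equality if $\nu=0$.
\end{prop}

\begin{proof}
By Lemma~\ref{splitting}(2), the right-hand side of \eqref{hilbert} equals $\sum_j(t^{c_j}-t^{3-c_j})$. So $\Phi(\be)=\Phi(\bc)$ by Lemma~\ref{ghost}. The last sum in the definition of $\Phi$ is the constant term of the Hilbert series of $N$, which is $a(C)$. Applying the symmetry $b\mapsto-b$ in the second and third sums, we find
\begin{align*}
\Phi(\be)&=\sum_{i\leq j}h(b_i+b_j+1)+\sum_{i<j}h(b_i+b_j-1)-\sum_{i,j}h(b_i+b_j)-a(C)\\
&=\#\{i<j\mid b_i+b_j\geq-1\}+\sum_i(2b_i+2)_+-a(C).
\end{align*}
Here we have used that $h(n)-h(n-1)=(n+1)_+$, so that $h(n+1)-2h(n)+h(n-1)$ is $1$ for $n\geq -1$ and $0$ otherwise. By symmetry again,
\begin{gather*}
\#\{i<j\mid b_i+b_j\geq-1\}=\binom d2-\#\{i<j\mid b_i+b_j\geq 2\},\\
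\sum_i(2b_i+2)_+=2d+\sum_i(2b_i-2)_+.
\end{gather*}
Together with \eqref{a}, this gives
\[
D-\Phi(\be)=\#\{i<j\mid b_i+b_j\geq 2\}+n_1-\sum_{b_i\geq 2}(b_i-2).
\]

The pairs counted on the right fall into three classes. There are $\binom{n_1}2$ pairs with $b_i=b_j=1$. Next, each $b_i\geq 2$ can be paired with each of the values $-1,\dots,2-b_i$, and all of these occur by Lemma~\ref{splitting}. So there are at least $\sum_{b_i\geq 2}(b_i-2)$ pairs with a negative member. Finally, at least $d/2$ of the $b_j$ are non-negative. So there are at least $\nu(d/2-1)/2$ pairs in which one member is at least $2$ and the other is non-negative. Adding up gives the inequality. If $\nu=0$, the last two classes are empty.
\end{proof}

\subsection{Bounding the small strata}

\begin{prop}\label{tight}\leavevmode
\begin{enumerate}
\item We have $\lim_{R\to\infty}\limsup_{d\to\infty}\Prob_{C\in\cS_d}(a(C)>R)=0$.
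\item For fixed $r$, the probability that $C\in\cS_d$ has $a$-number $r$ but does not have type $\be_{r,d}$ tends to $0$ as $d\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{total}, we may compare all counts with $q^D$. We apply Corollary~\ref{stratum} with the trivial bound $\rho\leq 1$.

Consider first the types with a given value $\nu\geq 1$. By Lemma~\ref{splitting}, we have $|b_j|\leq\nu+1$ for all $j$. So the entries of $\be$ lie in a fixed set of $2\nu+3$ integers, with multiplicities at most $d$. There are at most $(d+1)^{2\nu+3}$ such types, and $\prod_e\gamma(m_e)^{-1}\leq 4^{2\nu+3}$ for each. By Proposition~\ref{codim}, the number of curves with $\nu\geq 1$ is at most
\[
q^D\sum_{\nu\geq 1}(4d+4)^{2\nu+3}q^{-\nu(d-2)/4}=o(q^D).
\]

Now suppose that $\nu=0$ and $a(C)=r$. Then $n_1=r$ and $\bc=(0^r,1^{d-2r},2^r)$. By \eqref{hilbert} and Lemma~\ref{splitting}(1), the type of $C$ is $(0^r,1^{d-3r+l},2^l)$ for some $0\leq l\leq r$ with $d-3r+l\geq 0$. The number of curves of this type is at most
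\[
64\,q^{D-\binom{r+1}{2}-l(d-3r+l)}.
\]
Part (1) follows because $\sum_r(r+1)q^{-\binom{r+1}{2}}$ converges. For fixed $r$ and $l\geq 1$ the bound is $o(q^D)$, which gives (2).
\end{proof}

\section{Determinants of random symmetric matrices}\label{sec:local}

Throughout this section $r$ is fixed, $n=d-3r$ tends to infinity, and $m=r+n$. We let $M$ be a uniformly random element of $V(\be_{r,d})$. Thus
\[
M=\begin{pmatrix}M_3&M_2\\ M_2^t&M_1\end{pmatrix},
\]
where $M_i$ has entries in $S_i$, and the symmetric blocks $M_3$ and $M_1$ have sizes $r$ and $n$. The only other constraint is that $x_0x_1x_2$ does not appear on the diagonal of $M_3$. In particular, the distribution of $M$ is invariant under change of basis by $\GL_n(k)$ in the last $n$ coordinates.

\subsection{The main estimate and a reduction to moments}

\begin{prop}\label{smooth bound}
Let $T_1\subseteq T$ be finite sets of closed points. Let $\rho_{r,d}(T,T_1)$ be the probability that $\det M$ defines a smooth curve $C$ with $C\cap T=T_1$. Then
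\[
\limsup_{d\to\infty}\rho_{r,d}(T,T_1)\leq\delta\,\sigma(T,T_1).
\]
\end{prop}

The values of a linear form at more than three points are never independent. We will show that the kernels of $M$ at these points are nevertheless asymptotically independent, in the sense of moments. The use of moments here is modelled on their use for cokernels of random symmetric matrices, as in \cite{wood}.

For each closed point $x$, choose a coordinate which does not vanish at $x$ and dehomogenize with respect to it. Let $\partial_1,\partial_2$ be the derivatives in the two affine coordinates. Put
\[
K_x:=\ker M(x)\subseteq k(x)^m,\qquad\tau_x(v):=\bigl(v^t\,\partial_1M(x)\,v,\ v^t\,\partial_2M(x)\,v\bigr).
\]
We have $\partial_i\det M=\tr(\adj(M)\,\partial_iM)$. The matrix $\adj M(x)$ is zero if $\dim K_x\geq 2$, and it is a non-zero multiple of $vv^t$ if $K_x$ is a line spanned by $v$. So $\det M$ vanishes to order exactly one at $x$ if and only if $K_x$ is a line on which $\tau_x\neq 0$.

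Given $T_1\subseteq T$, we define random variables $Y_{x,j}$ and constants $\epsilon_x$ for $x\in T$ and $j\geq 0$.
\begin{itemize}
\item If $x\notin T_1$, then $Y_{x,j}$ is the number of $j$-dimensional subspaces $U\subseteq K_x$, and $\epsilon_x=1$.
\item If $x\in T_1$, then $Y_{x,j}$ is the number of flags $L\subseteq U\subseteq K_x$ with $\dim L=1$, $\dim U=j+1$ and $\tau_x|_L\neq 0$, and $\epsilon_x=(1-q_x^{-2})/(q_x-1)$.
\end{itemize}

\begin{prop}\label{moments}
For any integers $j_x\geq 0$,
\[
\lim_{d\to\infty}\EE\Bigl[\prod_{x\in T}Y_{x,j_x}\Bigr]=\prod_{x\in T}\epsilon_x\,\frac{q_x^{-\binom{j_x+1}{2}}}{\gamma_{q_x}(j_x)}.
\]
\end{prop}

We prove this in the next subsection, and first deduce the main estimate.

\begin{proof}[Proof of Proposition~\ref{smooth bound}]
The Gaussian binomial coefficients satisfy the recurrence $\binom sj_Q=\binom{s-1}{j-1}_Q+Q^j\binom{s-1}{j}_Q$. For $s\geq 1$, it gives the telescoping sum
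\[
\sum_{j=0}^J(-1)^jQ^{\binom j2}\binom sj_Q=(-1)^JQ^{\binom{J+1}2}\binom{s-1}{J}_Q.
\]
Fix an even $J$. The left-hand side is then non-negative for all $s\geq 0$, and equals $1$ for $s=0$. We apply this with $s=\dim K_x$ if $x\notin T_1$. If $x\in T_1$, we apply it with $s=\dim K_x/L$, for each line $L\subseteq K_x$ with $\tau_x|_L\neq 0$. It follows that
\[
Z_x:=\sum_{j=0}^J(-1)^jq_x^{\binom j2}Y_{x,j}
\]
is always non-negative. Moreover, $Z_x=1$ for all $x\in T$ on the event that $\det M$ vanishes to order exactly one at the points of $T_1$ and is non-zero at the points of $T\setminus T_1$. So the probability of this event is at most $\EE[\prod_xZ_x]$.

We let $d\to\infty$, using Proposition~\ref{moments}, and then let $J\to\infty$, using \eqref{euler2}. The upper limit of the probability is at most
\[
\prod_{x\in T}\epsilon_x\prod_{i\geq 0}(1-q_x^{-2i-1})=\sigma(T,T_1)\prod_{x\in T}\delta_x,\qquad\delta_x:=(1-q_x^{-3})\prod_{i\geq 1}(1-q_x^{-2i-1}).
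\]
Now apply this bound to a finite set $T'\supseteq T$, and sum over all $T_1'\subseteq T'$ with $T_1'\cap T=T_1$. We obtain
\[
\limsup_{d\to\infty}\rho_{r,d}(T,T_1)\leq\sigma(T,T_1)\prod_{x\in T'}\delta_x.
\]
As $T'$ exhausts the closed points, the product tends to $\delta$.
\end{proof}

\subsection{Proof of Proposition~\ref{moments}}
Put $u_x=j_x$ for $x\notin T_1$ and $u_x=j_x+1$ for $x\in T_1$, and put $u=\sum_xu_x\deg x$. By a \emph{family} we mean a collection $(U_x)_{x\in T}$ of subspaces $U_x\subseteq k(x)^m$ with $\dim U_x=u_x$. Implied constants may depend on $q$, $r$, $T$ and the $j_x$, but not on $n$.

Let $\Sigma$ be the set of geometric points above $T$. A family gives a subspace $U_\xi\subseteq\kb^m$ for each $\xi\in\Sigma$. All conditions that we impose below are $k$-linear in $M$, so their codimensions can be computed over $\kb$, where a condition at $x$ becomes a condition at each $\xi$ above $x$.

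Write $v=(v',v'')\in\kb^r\oplus\kb^n$. The span of the vectors $v''$, for $\xi\in\Sigma$ and $v\in U_\xi$, is Galois stable. So it equals $W_{\kb}$ for a subspace $W\subseteq k^n$, of dimension $w\leq u$. We call the family \emph{generic} if $w=u$. There are $O(q^{wn})$ choices for $W$, and $U_x\subseteq(k^r\oplus W)\otimes k(x)$. Hence there are $O(q^{wn})$ families with a given value of $w$. The total number of families is asymptotic to
\begin{equation}\label{families}
\prod_{x\in T}\frac{q_x^{u_xm-u_x^2}}{\gamma_{q_x}(u_x)}\asymp q^{un},
\end{equation}
so the proportion of generic families tends to $1$.

\begin{lemma}\label{nongeneric}
For a non-generic family, the probability that $U_x\subseteq K_x$ for all $x\in T$ is at most $q^{-(w+1)(n-w)}$.
\end{lemma}

\begin{proof}
After a change of basis, we may assume that $W$ is spanned by the first $w$ basis vectors of $k^n$. Truncate each of the last $n-w$ rows of $M$ to its first $r+w$ entries. These truncated rows are independent and uniformly distributed in $S_2^r\oplus S_1^w$. If $U_x\subseteq K_x$ for all $x$, then each of them is killed by the functionals
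\[
\varphi_{\xi,v}\colon(g_i)_{i\leq r+w}\longmapsto\sum_ig_i(\xi)v_i\qquad(\xi\in\Sigma,\ v\in U_\xi).
\]
Let $\Theta$ be the $\kb$-span of these functionals. It suffices to show that $\dim\Theta>w$.

Let $\ell$ be a linear form over $\kb$. Restricting functionals to the rows $(0,\ell y)$, with $y\in\kb^w$, gives a linear map
\[
p_\ell\colon\Theta\to W_{\kb},\qquad\varphi_{\xi,v}\mapsto\ell(\xi)v''.
\]
Choose $\ell_0$ with no zero on $\Sigma$, and $\ell_1$ such that $\ell_1/\ell_0$ separates the points of $\Sigma$. The map $p_{\ell_0}$ is surjective. Suppose that it is bijective. If $v\in U_\xi$ and $v''=0$, then $\varphi_{\xi,v}=0$, and so $v=0$. Thus each $U_\xi$ embeds in $W_{\kb}$. The endomorphism $p_{\ell_1}p_{\ell_0}^{-1}$ acts on the image of $U_\xi$ by the scalar $(\ell_1/\ell_0)(\xi)$. These scalars are distinct, so the sum of the images is direct. Hence $w=u$, contrary to our assumption.
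\end{proof}

\begin{lemma}\label{generic}
Fix a generic family, a subset $T_2\subseteq T_1$, and a line $L_x\subseteq U_x$ for each $x\in T_2$. The probability that $U_x\subseteq K_x$ for all $x\in T$ and $\tau_x|_{L_x}=0$ for all $x\in T_2$ is
\[
\prod_{x\in T}q_x^{-u_xm+\binom{u_x}{2}}\prod_{x\in T_2}q_x^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_2\subseteq\Sigma$ be the set of points above $T_2$, and put $u_\xi=\dim U_\xi$. We must show that the linear conditions in the statement have rank
\[
um-\sum_{\xi\in\Sigma}\binom{u_\xi}{2}+2|\Sigma_2|.
\]
The symmetric $m\times m$ matrices which kill a given subspace of dimension $u_\xi$ have codimension $u_\xi m-\binom{u_\xi}2$. So the rank is at most this number.

For the reverse inequality, choose a basis of each $U_\xi$, containing a generator of the line $L_\xi$ when $\xi\in\Sigma_2$. List all of these vectors as $v_1,\dots,v_u$, with $v_a\in U_{\xi_a}$. Since the family is generic, after a change of basis over $\kb$ we may assume that $v_1'',\dots,v_u''$ are the first $u$ basis vectors of $\kb^n$.

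On the subspace $M_3=0$, the first $r$ coordinates of the equation $M(\xi_a)v_a=0$ say that the $a$-th column of $M_2$ vanishes at $\xi_a$. These are $ur$ independent conditions, and they hold identically on the smaller subspace $M_3=M_2=0$. On that subspace, the remaining conditions say that the $a$-th column of $M_1$ vanishes at $\xi_a$, and that $(M_1)_{aa}$ vanishes to order two at $\xi_a$ whenever $v_a$ spans one of the chosen lines. Each condition involves a single entry of $M_1$. We count them entry by entry, up to symmetry.
\begin{itemize}
\item An entry $(i,a)$ with $a\leq u<i$ is subject to one condition.
\item An entry $(a,b)$ with $a<b\leq u$ is subject to two independent conditions if $\xi_a\neq\xi_b$, and to one otherwise.
\item An entry $(a,a)$ with $a\leq u$ is subject to three independent conditions if $v_a$ spans a chosen line, and to one otherwise.
\end{itemize}
The total is $un-\sum_\xi\binom{u_\xi}2+2|\Sigma_2|$. Adding $ur$ gives the result.
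\end{proof}

We now expand $\EE[\prod_xY_{x,j_x}]$ as a sum over families $(U_x)$ and over lines $L_x\subseteq U_x$ for $x\in T_1$. By Lemma~\ref{nongeneric}, the non-generic families contribute
\[
\sum_{w<u}O\bigl(q^{wn}q^{-(w+1)(n-w)}\bigr)=O(q^{-n}).
\]
By Lemma~\ref{generic} and inclusion--exclusion over $T_2$, each generic family contributes
\[
\prod_{x\in T}q_x^{-u_xm+\binom{u_x}{2}}\prod_{x\in T_1}\frac{q_x^{u_x}-1}{q_x-1}\,(1-q_x^{-2}).
\]
Multiplying by \eqref{families}, we see that the expectation tends to
\[
\prod_{x\in T}\frac{q_x^{-\binom{u_x+1}{2}}}{\gamma_{q_x}(u_x)}\prod_{x\in T_1}(q_x^{u_x}-1)\,\epsilon_x.
\]
Finally, we have $(Q^{j+1}-1)Q^{-\binom{j+2}2}/\gamma_Q(j+1)=Q^{-\binom{j+1}2}/\gamma_Q(j)$. This proves Proposition~\ref{moments}, and with it Proposition~\ref{smooth bound}. \qed

\section{The distribution of the $a$-number}\label{sec:proof}

We now combine the two previous sections. We will need the value of $\delta$. The formula for $\zeta$ and \eqref{euler2} give
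\[
\prod_{i\geq 1}\zeta(2i+1)^{-1}=\prod_{i\geq 1}(1-q^{-2i-1})(1-q^{-2i})(1-q^{-2i+1})=\frac{\pi_0\,\gamma(\infty)}{1-q^{-1}},
\]
and therefore
\begin{equation}\label{delta}
\frac{(1-q^{-1})\,\zeta(3)\,\delta}{\gamma(\infty)}=\pi_0.
\end{equation}

\subsection{Proof of Theorem~\ref{main}}
Fix $T$, and write
\[
P_d(r,T_1):=\Prob_{C\in\cS_d}\bigl(a(C)=r\text{ and }C\cap T=T_1\bigr).
\]
We begin with the upper bound. Fix $r$ and $T_1$. By Proposition~\ref{tight}(2), we need only count curves of type $\be_{r,d}$. For this type we have $z=0$, $\nu=0$ and $n_1=r$. By Corollary~\ref{stratum} and Proposition~\ref{codim}, the number of such curves with $C\cap T=T_1$ is at most
\[
\rho_{r,d}(T,T_1)\,\frac{q^{D-\binom{r+1}{2}}}{\gamma(r)\,\gamma(d-3r)}.
\]
We divide by \eqref{total} and apply Proposition~\ref{smooth bound} and \eqref{delta}. This gives
\begin{equation}\label{upper}
\limsup_{d\to\infty}P_d(r,T_1)\leq\frac{\pi_0\,q^{-\binom{r+1}{2}}}{\gamma(r)}\,\sigma(T,T_1)=\pi_r\,\sigma(T,T_1).
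\end{equation}

For the lower bound, let $R\geq r$. Then
\[
P_d(r,T_1)=1-\Prob_{C\in\cS_d}(a(C)>R)-\sum P_d(r',T_1'),
\]
where the finite sum runs over the pairs $(r',T_1')\neq(r,T_1)$ with $r'\leq R$ and $T_1'\subseteq T$. By \eqref{euler1}, the numbers $\pi_{r'}\sigma(T,T_1')$ add up to $1$ when summed over all pairs. Applying \eqref{upper} to each term, we get
\[
\liminf_{d\to\infty}P_d(r,T_1)\geq\pi_r\,\sigma(T,T_1)-\limsup_{d\to\infty}\Prob_{C\in\cS_d}(a(C)>R).
\]
The last term tends to $0$ as $R\to\infty$, by Proposition~\ref{tight}(1). This proves the second assertion of the theorem. The first is the case $T=\emptyset$. \qed

\subsection{Proof of Theorem~\ref{determinants}}
The space $V(\be_{0,d})$ consists of all symmetric $d\times d$ matrices of linear forms. So the probability in question is $\rho_d:=\rho_{0,d}(\emptyset,\emptyset)$, and Proposition~\ref{smooth bound} gives $\limsup\rho_d\leq\delta$.

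Conversely, if $C$ is ordinary, then all $b_j$ vanish by \eqref{a} and Lemma~\ref{splitting}(2). So $C$ has type $\be_{0,d}$. By Corollary~\ref{stratum}, Theorem~\ref{main} and \eqref{total},
\[
\rho_d\geq\gamma(d)\,q^{-D}\,\#\{C\in\cS_d\mid a(C)=0\}=\frac{\gamma(\infty)\,\pi_0}{(1-q^{-1})\,\zeta(3)}+o(1).
\]
The right-hand side is $\delta+o(1)$ by \eqref{delta}. \qed

\end{document}
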